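\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

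\title{Integral points in orbits and the Laurent phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional converse to the Laurent phenomenon. Let $f$ be a dominant rational self-map of a variety over a number field, with first dynamical degree larger than the second. If a rational function $\varphi$ takes $S$-integral values along a single Zariski dense orbit, then the functions $\varphi\circ f^n$ have only finitely many polar divisors in total. We also prove an analogue of Siegel's three-pole theorem along generic orbits of such maps, in every dimension. An application to recurrences is that an invertible rational recurrence of order two with one integer solution of doubly exponential growth has the Laurent property. An application to cluster algebras is that, in indefinite rank two, a single positive integral frieze determines the cluster algebra inside its field of fractions.
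\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cluster algebras produce integral points because the denominators in their recurrences cancel identically. In this paper, we show that for a large class of rational maps there is no other mechanism: one sufficiently general integral orbit already forces the cancellation. The class contains every birational surface map of positive entropy, and it contains maps in all dimensions. We apply the result to recurrences of order two, to birational maps of surfaces, and to friezes.

\subsection*{Integer solutions of recurrences}
The Laurent phenomenon of Fomin--Zelevinsky \cite{FZ} accounts for the existence of positive integral friezes for every symmetrizable generalized Cartan matrix $C$ \cite{ARS}. Zhang \cite{Zhang} uses these friezes to obtain infinitely many positive integral points on the acyclic cluster variety $Y_1(C)$ whenever $C$ has infinite type, and de Saint Germain--Zhang \cite{dSGZ} carry the method over to the surfaces $xyz=G(x,y)$. The chains of solutions of Mordell \cite{Mordell}, Schinzel \cite{Schinzel} and Koll\'ar--Li \cite{KL} are of the same kind. In each case a rational map is iterated, and the divisions come out exactly for an algebraic reason.

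This raises the converse question. Can a recurrence whose denominators do \emph{not} cancel identically still produce integers, for a fortunate choice of initial values? In dimension one, the answer comes from two classical theorems. Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\calo_S$ the ring of $S$-integers.

\begin{theorem}[Siegel \cite{Siegel} and Silverman \cite{Silverman}]
\label{thm:classical}
Let $\varphi,f\in K(t)$ with $\deg f\geq2$.
\begin{enumerate}[(a)]
\item If $\varphi$ has at least three distinct poles in $\PP^1(\Qbar)$, then $\varphi(t)\in\calo_S$ for only finitely many $t\in K$.
\item If an orbit of $f$ contains infinitely many $S$-integers, then $f\circ f$ is a polynomial.
\end{enumerate}
\end{theorem}

In higher dimensions, Yasufuku \cite{Yasufuku} obtained analogues of (b), the general ones under Vojta's conjecture. Unconditional results for endomorphisms of projective spaces include the recent work of Huang--Xie \cite{HX}. Recurrences, however, define maps with points of indeterminacy. These points are where numerators and denominators cancel, so they cannot be ignored. Our first result is the most concrete case of what we prove.

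\begin{maincorollary}[An application of Theorem \ref{thm:laurent} to recurrences]
\label{cor:recurrence}
Let $R\in\Q(x,y)$ have degree $q\geq1$ as a rational function of $x$. Starting from indeterminates $x_0,x_1$, define $x_{n+2}=R(x_n,x_{n+1})$. Suppose that the same recurrence has a solution $(a_n)_{n\geq0}$ in integers, at which the denominator of $R$ never vanishes, such that
\[
\alpha:=\limsup_{n\to\infty}\big(\log(2+|a_n|)\big)^{1/n}>q.
\]
\begin{enumerate}
\item There is a nonzero $\Delta\in\Z[x_0,x_1]$ such that $x_n\in\Z[x_0,x_1,\Delta^{-1}]$ for all $n\geq0$.
\item If $q=1$, then $\alpha$ is an algebraic integer of degree at most $2$.
\end{enumerate}
\end{maincorollary}

\begin{remark}
For the frieze recurrence $x_nx_{n+2}=x_{n+1}^a+1$ one can take $\Delta=x_0x_1$. In general $\Delta$ need not be a monomial, as one sees by adding a constant to all terms. The strict inequality $\alpha>q$ cannot be relaxed. The Catalan numbers satisfy
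\[
a_{n+2}=\frac{2a_{n+1}(8a_n+a_{n+1})}{10a_n-a_{n+1}}
\]
with $\alpha=q=1$, and (1) fails for this recurrence (Example \ref{ex:catalan}).
\end{remark}

To state the general result, let $X$ be a smooth projective geometrically integral variety of dimension $d\geq2$ over $K$. Let $f\colon X\dashrightarrow X$ be a dominant rational map over $K$, with dynamical degrees $\lambda_1,\ldots,\lambda_d$ (see Section \ref{sec:degrees}). We say that $P\in X(K)$ has a \emph{dense orbit} if $f$ is defined at every $P_n:=f^n(P)$ and these points are Zariski dense. For an ample Weil height $h\geq1$, put
\[
\alpha_f(P):=\limsup_{n\to\infty}h(P_n)^{1/n}\geq1.
\]
For $\varphi\in K(X)^\times$, let $\Pi_n$ be the sum of the geometric prime divisors of $X$ that are poles of $\varphi\circ f^n$ but of no $\varphi\circ f^i$ with $0\leq i<n$. Thus $\Pi_n$ records the new factors in the denominator of the $n$-th iterate. We say that $(f,\varphi)$ has the \emph{Laurent property} if $\Pi_n=0$ for all large $n$. This does not depend on the birational model $X$. On affine space it says that all $\varphi\circ f^n$ become polynomials after one fixed polynomial is inverted.

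\begin{maintheorem}
\label{thm:laurent}
Suppose that $P\in X(K)$ has a dense orbit, and that $\varphi(P_n)\in\calo_S$ for every $n$ such that $\varphi$ is regular at $P_n$.
\begin{enumerate}
\item If $\lambda_1>\lambda_2$, then $(f,\varphi)$ has the Laurent property.
\item For arbitrary $f$, if $\alpha_f(P)>\lambda_2/\lambda_1$, then
\[
\limsup_{n\to\infty}(\deg\Pi_n)^{1/n}\leq\lambda_2/\lambda_1 .
\]
\end{enumerate}
\end{maintheorem}

\begin{remark}
We do not assume that $f$ is invertible, that it is algebraically stable, or that its singularities are confined. A birational surface map has $\lambda_2=1$, so (1) applies to it whenever its algebraic entropy $\log\lambda_1$ is positive. For a birational map of a threefold with $\lambda_1\neq\lambda_2$, part (1) applies to either $f$ or $f^{-1}$. Example \ref{ex:catalan} shows that (1) can fail when $\lambda_1=\lambda_2>1$, and that the bound in (2) can be attained.
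\end{remark}

The idea of the proof is that, after pulling back by a high iterate $f^m$, divisors on $X$ behave like divisors on a curve. Up to an error of size about $(\lambda_2/\lambda_1)^m$, their positivity and their volume are governed by their degree alone. The geometric ingredients, developed in Section \ref{sec:geometry}, are:
\begin{itemize}
\item a volume estimate that makes this precise (Lemma \ref{lem:volume}); and
\item a gap theorem: the degrees of the preimages of a non-periodic prime divisor grow either at rate $\lambda_1$ or at rate at most $\lambda_2/\lambda_1$ (Proposition \ref{prop:gap}).
\end{itemize}
The first is an application of Siu's inequality in the manner of Boucksom--Favre--Jonsson \cite{BFJ-volume} and Xie \cite{Xie}, and it is related to the spectral gap for $\lambda_1^2>\lambda_2$ in \cite{BFJ-degree,DangFavre}. The second is the main new step. The arithmetic ingredients, used in Section \ref{sec:arithmetic}, are:
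\begin{itemize}
\item the approach of Corvaja--Zannier \cite{CZ-curves,CZ-surfaces} to Siegel's theorem through the subspace theorem, in the form given by Ru--Vojta \cite{RV}; and
\item the theorem of Bell--Ghioca--Tucker \cite{BGT} that a dense orbit visits a proper subvariety with density zero.
\end{itemize}

\subsection*{Counting integral values along an orbit}
When the Laurent property fails, integral values are in fact rare and denominators are large. For $a\in K$, put
\[
N_S(a):=\sum_{v\notin S}\log^+\|a\|_v ,
\]
with absolute values normalized as in the absolute Weil height. It vanishes exactly on $\calo_S$, and for $\calo_S=\Z$ it is the logarithm of the denominator of $a$.

``Almost all $n$'' will mean all $n\geq0$ outside a set of natural density zero. A dense orbit is \emph{generic} if it has only finitely many points in each proper closed subset. A prime divisor $D\subset X$ is \emph{periodic} if some $f^n$ with $n\geq1$ maps $D$ dominantly to $D$. It is \emph{wandering} if it is not periodic and, for infinitely many $n$, the map $f^n$ sends some prime divisor of $X$ dominantly to $D$.

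\begin{maintheorem}
\label{thm:siegel}
Suppose that $\lambda_1>\lambda_2$ and that $P\in X(K)$ has a dense orbit. Let $\varphi\in K(X)^\times$.
\begin{enumerate}
\item Assume that the orbit is generic or that $f$ is a birational surface map. If $(f,\varphi)$ does not have the Laurent property, then for every $\theta$ with $1<\theta<\lambda_1$,
\[
N_S(\varphi(P_n))>\theta^n\quad\text{for almost all }n.
\]
\item Assume that the orbit is generic. If $\varphi$ has poles along three distinct wandering prime divisors, then there is a $\kappa>0$ such that
\[
N_S(\varphi(P_n))\geq\kappa\,h(P_n)\quad\text{for all large }n.
\]
In particular, $\varphi(P_n)\in\calo_S$ for only finitely many $n$.
\end{enumerate}
\end{maintheorem}

Part (2) is the analogue of Theorem \ref{thm:classical}(a). The number three does not depend on the dimension, and the divisors need be neither ample nor in general position.

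For surfaces, the Laurent property has a geometric meaning. It places every integral orbit in the setting of \cite{Zhang,dSGZ,KL}, where a regular map of an affine surface is iterated.

\begin{maincorollary}[An application of Theorem \ref{thm:siegel} to surfaces]
\label{cor:surface}
Let $f$ be a birational surface map with $\lambda_1>1$, and let $P$ have a dense orbit. Suppose that a nonconstant $\varphi\in K(X)$ satisfies $\varphi(P_n)\in\calo_S$ for a set of $n$ of positive upper density. Then $f$ is birationally conjugate over $\Qbar$ to an endomorphism of a normal affine surface on which $\varphi$ is regular. In particular, $\lambda_1$ is an algebraic integer of degree at most $2$.
\end{maincorollary}

Our last application concerns the rank-two varieties $Y_1(C)$ of \cite{Zhang}. It shows that the cluster algebra $\cala_C\otimes\Q$ can be read off from the arithmetic of any one positive integral frieze: it is the ring of rational functions whose values on the columns have bounded denominators.

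\begin{maincorollary}[An application to friezes]
\label{cor:frieze}
Let $C=\begin{psmallmatrix}2&-b\\-a&2\end{psmallmatrix}$ with positive integers $a,b$ such that $ab\geq5$. Let $(F_{1,n},F_{2,n})_{n\geq0}$ be consecutive columns of a positive integral $C$-frieze. If $\varphi\in\Q(x_1,x_2)$ does not lie in $\cala_C\otimes\Q$, then there is a $\kappa>0$ such that, for all large $n$, the denominator of $\varphi(F_{1,n},F_{2,n})$ is at least $\max(F_{1,n},F_{2,n})^\kappa$.
\end{maincorollary}

This is a nonlinear counterpart of the theorem of Corvaja--Zannier \cite{CZ-ratio} on quotients of linear recurrences. It is also close to the estimates of Matsuzawa \cite{Matsuzawa} for greatest common divisors along orbits.

Three cases remain outside our results. Since $\alpha_f(P)\leq\lambda_1$, Theorem \ref{thm:laurent} says nothing when $\lambda_2=\lambda_1^2$. When $\lambda_1\leq\lambda_2<\lambda_1^2$, the growth hypothesis in Theorem \ref{thm:laurent}(2) has to be checked for the given orbit, although the Kawaguchi--Silverman conjecture \cite{KS} predicts that it always holds. Finally, we do not know whether one wandering pole is enough in Theorem \ref{thm:siegel}(2).

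\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Divisors under iteration}
\label{sec:geometry}

In this section we work over $\Qbar$.

\subsection{Models and degrees}
\label{sec:degrees}
A \emph{model} of $X$ is a smooth projective variety with a birational morphism to $X$. Divisors on different models are added and intersected after pulling back to a common model. For $\R$-divisors we write $F\leq F'$ if $F'-F$ is effective, and $F\preceq F'$ if $F'-F$ is pseudoeffective. An intersection number of nef divisors is nondecreasing in each argument with respect to $\preceq$.

Fix an ample divisor $H$ on $X$. Let $H_m:=(f^m)^*H$, taken on a model on which $f^m$ is a morphism. It is nef and big. Put
\[
\deg F:=(F\cdot H_0^{d-1}),\qquad e_k(m):=(H_m^k\cdot H_0^{d-k}),\qquad \lambda_k:=\lim_{m\to\infty}e_k(m)^{1/m}.
\]
These limits exist, are birational invariants, are at least $1$, and form a log-concave sequence with $\lambda_0=1$ \cite{DS,Dang}. We abbreviate
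\[
\lambda:=\lambda_1,\qquad\mu:=\lambda_2/\lambda_1 .
\]
Log-concavity gives $\lambda_{k+1}\leq\lambda\mu^k$ for $0\leq k<d$.

Siu's inequality \cite[Theorem 2.2.15 and Example 2.2.33]{Lazarsfeld} states that, for nef $\R$-divisors $A$ and $B$,
\begin{equation}
\label{eq:siu}
\vol(A-B)\geq(A^d)-d\,(A^{d-1}\cdot B).
\end{equation}
We fix a constant $c>d$, depending only on $(X,H)$, such that
\begin{equation}
\label{eq:c1}
F\preceq c\,(\deg F)\,H\quad\text{for every effective divisor $F$ on $X$.}
\end{equation}
It exists because the pseudoeffective classes of degree $1$ on $X$ form a compact set. Since $c>d$, \eqref{eq:siu} also shows that
\begin{equation}
\label{eq:c2}
c\,e_1(m)H_0-H_m\quad\text{is big for every }m.
\end{equation}

The next estimate is the basic tool of the paper. For $\rho>\mu$, put
\[
r_\rho(m):=\sum_{k=1}^{d-1}\binom{d-1}{k}\rho^{-km}e_{k+1}(m).
\]

\begin{lemma}
\label{lem:volume}
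Let $\rho>\mu$. Then $r_\rho(m)/e_1(m)$ tends to $0$ exponentially fast. If $M$ and $N$ are nef $\R$-divisors on a model, with $M\preceq aH_m$ and $N\preceq bH_m$ for some $a,b>0$, then
\[
\vol(a\rho^mH_0+M-N)\geq d\,(a\rho^m)^{d-1}\big(\deg M-\deg N-b\,r_\rho(m)\big).
\]
\end{lemma}

\begin{proof}
The first assertion holds because $\rho^{-k}\lambda_{k+1}\leq\lambda(\mu/\rho)^k<\lambda$ for $k\geq1$. For the second, let $L=a\rho^mH_0$. We have $(L+M)^d\geq d\,(L^{d-1}\cdot M)$. For $1\leq k\leq d-1$, we also have
\[
(L^{d-1-k}\cdot M^k\cdot N)\leq(a\rho^m)^{d-1-k}a^kb\,e_{k+1}(m)=(a\rho^m)^{d-1}\,b\,\rho^{-km}e_{k+1}(m).
\]
Now apply \eqref{eq:siu} with $A=L+M$ and $B=N$, and expand $(L+M)^{d-1}$.
\end{proof}

\subsection{Preimages of a prime divisor}
For a valuation $v$ of $\Qbar(X)$, let $f_*v$ be the valuation $\psi\mapsto v(\psi\circ f)$. Let $E\subset X$ be a prime divisor. The valuation $f^n_*\ord_E$ is discrete and its residue field has transcendence degree $d-1$. It is therefore a multiple of the order of vanishing along a prime divisor on some model \cite[Lemma 2.45]{KM}. It is a multiple of $\ord_D$ for a prime divisor $D\subset X$ exactly when $f^n$ maps $E$ dominantly to $D$. If there is no such $D$, we say that $f^n$ \emph{contracts} $E$. Since $f^n$ is generically finite, it contracts only finitely many prime divisors.

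\begin{definition}
For a prime divisor $D\subset X$ and $n\geq0$, let
\[
D^{(n)}:=\sum_E r_E\,E,\qquad\delta_n(D):=\deg D^{(n)},
\]
where the sum is over the prime divisors $E\subset X$ such that $f^n_*\ord_E=r_E\ord_D$ for some $r_E\geq1$. We call $D$ \emph{fast} if $\delta_n(D)^{1/n}\to\lambda$.
\end{definition}

Let $D'$ be the strict transform of $D$ on any model. The coefficient of $E$ in the pullback $(f^n)^*D'$ is $r_E$, so
\begin{equation}
\label{eq:delta}
\delta_n(D)\leq\deg\,(f^n)^*D'\leq c\,(\deg D)\,e_1(n).
\end{equation}

\begin{lemma}
\label{lem:nonperiodic}
Let $D\subset X$ be a prime divisor that is not periodic.
\begin{enumerate}[(a)]
\item If $n\neq n'$, then $D^{(n)}$ and $D^{(n')}$ have no common component.
\item Fix $m\geq1$ and a model $Y$ on which $f^m$ is a morphism. For all large $n$, the strict transform of $D^{(n)}$ on $Y$ satisfies
$\widetilde D^{(n)}\preceq c\,\delta_{n-m}(D)\,H_m$.
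\end{enumerate}
\end{lemma}

\begin{proof}
If there is a common component and $n<n'$, then $f^{n'-n}_*\ord_D$ is a multiple of $\ord_D$, so $D$ is periodic. This proves (a).

By (a), when $n$ is large no component $E$ of $D^{(n)}$ is contracted by $f^m$. Write $f^m_*\ord_E=r\ord_{E'}$. Then $E'$ has coefficient $r_E/r$ in $D^{(n-m)}$. Hence $\widetilde D^{(n)}\leq(f^m)^*D^{(n-m)}$ on $Y$, and (b) follows from \eqref{eq:c1}.
\end{proof}

\begin{proposition}[The gap theorem]
\label{prop:gap}
Let $D\subset X$ be a prime divisor that is not periodic. If $\limsup_n\delta_n(D)^{1/n}>\mu$, then $D$ is fast. In particular, if $\lambda_1>\lambda_2$, then every wandering prime divisor is fast.
\end{proposition}

\begin{proof}
The second assertion follows from the first, because the $\delta_n(D)$ are integers. Write $\delta_n=\delta_n(D)$ and choose
\[
\mu<\rho_0<\rho<\limsup_n\delta_n^{1/n}.
\]
By \eqref{eq:delta} we have $\rho<\lambda$. Put $\Lambda=\Lambda(m):=e_1(2m)/(8e_1(m))$, so that $\Lambda^{1/m}\to\lambda$. Fix any $m$ large enough that
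\begin{equation}
\label{eq:mlarge}
\Lambda>\rho^m,\qquad r_{\rho_0}(m)<e_1(m),\qquad 2c\,(\rho_0/\rho)^me_1(m)<\Lambda .
\end{equation}
Call $n\geq m$ \emph{good} if $\delta_n>\rho^m\delta_{n-m}$. There are infinitely many good $n$, since otherwise $\delta_n=O(\rho^n)$. We will show that
\begin{equation}
\label{eq:claim}
\delta_{n+m}\geq\Lambda\delta_n\quad\text{for every sufficiently large good }n.
\end{equation}

\emph{Step 1: a linear form that bounds $\delta_{n+m}$ from below.}
Choose a model $\pi\colon Y\to X$ on which $f^m$ is a morphism, and on which $f^m_*\ord_E$ is centered at a divisor for each of the finitely many $E$ contracted by $f^m$. Then $\pi^{-1}\circ f^m\colon X\dashrightarrow Y$ contracts no prime divisor of $X$. Resolve this map by a model $p\colon Z\to X$ and a morphism $g\colon Z\to Y$. For $F\in N^1(Y)_\R$, set
\[
\ell(F):=(g^*F\cdot(p^*H)^{d-1}).
\]
The linear form $\ell$ is nonnegative on pseudoeffective classes, and
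\[
\ell(H_0)=e_1(m),\qquad\ell(H_m)=e_1(2m).
\]
Let $\widetilde D^{(n)}$ be the strict transform of $D^{(n)}$ on $Y$. Since nothing is contracted, each component of $p_*g^*\widetilde D^{(n)}$ dominates a component of $\widetilde D^{(n)}$. Ramification indices multiply, so $p_*g^*\widetilde D^{(n)}\leq D^{(n+m)}$. Therefore
\[
\ell(\widetilde D^{(n)})\leq\delta_{n+m}.
\]

\emph{Step 2: a movable limit.}
Suppose that $\delta_{n+m}<\Lambda\delta_n$ for infinitely many good $n$. For large such $n$, Lemma \ref{lem:nonperiodic}(b) gives
\[
0\preceq\widetilde D^{(n)}/\delta_n\preceq c\rho^{-m}H_m .
\]
The pseudoeffective cone is closed and contains no line, so these classes lie in a compact subset of $N^1(Y)_\R$. Let $\xi$ be the limit of a subsequence. Then $\deg\xi=1$, $\ell(\xi)\leq\Lambda$ and $\xi\preceq c\rho^{-m}H_m$. As $H_m$ is big, there is a $\Q$-divisor $\Xi$ close to $\xi$ such that $\Xi-\xi$ is ample and
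\begin{equation}
\label{eq:Xi}
\deg\Xi\geq1,\qquad\ell(\Xi)\leq2\Lambda,\qquad\Xi\preceq2c\rho^{-m}H_m .
\end{equation}

Ampleness is an open condition, so $\Xi-\widetilde D^{(n)}/\delta_n$ is an ample $\Q$-divisor for two different values of $n$. The base locus of a sufficiently divisible multiple of $\Xi$ lies in both of these divisors $\widetilde D^{(n)}$. By Lemma \ref{lem:nonperiodic}(a), it has codimension at least $2$. After resolving it, we can write $\Xi=M+G$ on a higher model, with $M$ nef and with $G$ effective and exceptional over $Y$. In particular, $\deg M=\deg\Xi\geq1$ and $M\preceq2c\rho^{-m}H_m$.

\emph{Step 3: proof of \eqref{eq:claim}.}
Apply Lemma \ref{lem:volume} with the parameter $\rho_0$ and with
\[
a=2c\rho^{-m},\qquad b=\frac1{2e_1(m)},\qquad N=bH_m .
\]
Here $\deg N=1/2$, and $b\,r_{\rho_0}(m)<1/2$ by \eqref{eq:mlarge}. So $a\rho_0^mH_0+M-N$ is big. Adding $G$, we find that
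\[
2c\,(\rho_0/\rho)^mH_0+\Xi-\frac1{2e_1(m)}H_m
\]
is big on $Y$. Applying $\ell$ and using \eqref{eq:mlarge} gives
\[
\ell(\Xi)\geq\frac{e_1(2m)}{2e_1(m)}-2c\,(\rho_0/\rho)^me_1(m)>3\Lambda .
\]
This contradicts \eqref{eq:Xi}, and \eqref{eq:claim} is proved.

\emph{Step 4: iteration.}
Let $n$ be large and good. Since $\Lambda>\rho^m$, \eqref{eq:claim} shows that $n+m$ is good too. Hence $\delta_{n+jm}\geq\Lambda^j$ for all $j\geq0$. Taking degrees in Lemma \ref{lem:nonperiodic}(b) for the first iterate gives $\delta_{i+1}\leq c\,e_1(1)\,\delta_i$ for large $i$. The lower bound therefore passes, up to a constant factor, to the indices between the terms of the progression. Thus $\liminf_i\delta_i^{1/i}\geq\Lambda^{1/m}$. Letting $m\to\infty$ and using \eqref{eq:delta}, we conclude that $D$ is fast.
\end{proof}

\subsection{New poles}
Recall the divisors $\Pi_n$ attached to $\varphi$ in the introduction. By definition, no two of them have a common component.

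\begin{lemma}
\label{lem:newpoles}
If $\limsup_n(\deg\Pi_n)^{1/n}>\mu$, then $\Pi_n$ has a fast component for every large $n$.
\end{lemma}

\begin{proof}
Choose $n_0$ such that no component of $\Pi_n$ with $n>n_0$ is contracted by $f$. Let $E$ be such a component, and write $f_*\ord_E=r\ord_{E'}$. Then
\[
\ord_E(\varphi\circ f^{i+1})=r\ord_{E'}(\varphi\circ f^i)\quad\text{for all }i\geq0,
\]
so $E'$ is a component of $\Pi_{n-1}$. Consequently, for $n\geq n_0$ and $j\geq0$, the map $f^j$ sends each component of $\Pi_{n+j}$ dominantly to a component of $\Pi_n$. This gives
\[
\deg\Pi_{n+j}\leq\sum_{D\subset\Pi_n}\delta_j(D).
\]
So for every $n\geq n_0$, some component $D$ of $\Pi_n$ satisfies $\limsup_j\delta_j(D)^{1/j}>\mu$.

Suppose that a component of $\Pi_n$ with $n\geq n_0$ is periodic. Up to scaling, its valuation lies in a finite cycle of $f_*$, and that cycle contains the valuation of a component of $\Pi_{n_0}$. Only finitely many prime divisors arise in this way. Hence $\Pi_n$ has no periodic component when $n$ is large, and Proposition \ref{prop:gap} applies.
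\end{proof}

\begin{example}
\label{ex:catalan}
Consider the map
\[
g(t,u)=\Big(t+1,\ \frac{4t+2}{t+2}\,u\Big).
\]
The orbit of $(0,1)$ consists of the integral points $(n,\mathrm{Cat}_n)$, where $\mathrm{Cat}_n$ is the $n$-th Catalan number. On the other hand,
\[
u\circ g^n=u\prod_{j=0}^{n-1}\frac{4t+4j+2}{t+j+2}
\]
acquires the new pole $t=-n-1$ at each step $n\geq1$. In the birational coordinates $(u,u\circ g)$, the map $g$ is the Catalan recurrence of the introduction.

Now let $f(t,u,w)=(g(t,u),w^2)$, $P=(0,1,2)$ and $\varphi=u$. Then $\lambda_1=\lambda_2=\alpha_f(P)=2$. The orbit is dense, because distinct monomials in $n$, $\mathrm{Cat}_n$ and $2^{2^n}$ have different orders of growth. We have $(\deg\Pi_n)^{1/n}\to1=\mu$.
\end{example}

\subsection{Fast divisors behave like points on a curve}
For a big divisor $L$ and a nonzero effective divisor $F$, put
\[
\beta(L,F):=\frac1{\vol(L)}\int_0^\infty\vol(L-tF)\,dt .
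\]
On a curve, this equals $\frac12\deg L/\deg F$. Pullbacks of fast divisors come close to the same value.

\begin{lemma}
\label{lem:beta}
Let $E\subset X$ be a fast prime divisor, let $E'$ be its strict transform on a model $X'$, and let $\rho$ be a rational number with $\mu<\rho<\lambda$. On a model on which $f^m$ lifts to a morphism to $X'$, put
\[
F_m:=(f^m)^*E',\qquad T_m:=e_1(m)/\deg F_m,\qquad L_m:=\rho^mH_0+H_m .
\]
Then the following hold for all large $m$.
\begin{enumerate}[(a)]
\item The divisor $\rho^mH_0+T_mF_m-\frac9{10}H_m$ is big.
\item We have $\beta(L_m,F_m)\geq\frac25T_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an ample divisor $A$ on $X'$ such that $A+E'$ is ample, and choose $c'>0$ with $A+E'\preceq c'H_0$. Put $A_m=(f^m)^*A$. Fix $\rho_0$ with $\mu<\rho_0<\rho$, and let
\[
a=(\rho/\rho_0)^m,\qquad b=1+c'T_m .
\]
By \eqref{eq:delta} we have $T_m\leq e_1(m)/\delta_m(E)$. Since $E$ is fast, $b$ grows subexponentially in $m$. Hence $a\geq b$ for large $m$, and $b\,r_{\rho_0}(m)=o(e_1(m))$. We use Lemma \ref{lem:volume} with these values of $\rho_0$, $a$ and $b$. Note that $a\rho_0^m=\rho^m$.

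For (a), take $M=T_m(A_m+F_m)$ and $N=T_mA_m+\frac9{10}H_m$. Both are nef and $\preceq bH_m$, and $\deg M-\deg N=e_1(m)/10$. So the volume is positive for large $m$.

For (b), let $0\leq t\leq T_m$ and take $M=H_m+tA_m$ and $N=t(A_m+F_m)$. We obtain, uniformly in $t$,
\[
\vol(L_m-tF_m)\geq d\,\rho^{m(d-1)}e_1(m)\big(1-t/T_m-o(1)\big).
\]
Since $\mu<\rho<\lambda$, the term $k=1$ dominates in
\[
\vol(L_m)=\sum_{k=0}^d\binom dk\rho^{m(d-k)}e_k(m)=d\,\rho^{m(d-1)}e_1(m)\big(1+o(1)\big).
\]
Integrating over $0\leq t\leq T_m$ gives $\beta(L_m,F_m)\geq(\frac12-o(1))T_m$.
\end{proof}

\section{Integral values along orbits}
\label{sec:arithmetic}

In Section \ref{sec:inequality} we show that integrality with respect to three fast divisors limits the growth of heights. We deduce Theorem \ref{thm:laurent} in Section \ref{sec:proofB} and Theorem \ref{thm:siegel} in Section \ref{sec:proofC}.

\subsection{Heights}
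We use the standard properties of global and local heights \cite[Part B]{HS}. In particular, a height attached to a big $\R$-divisor is bounded below on a dense open set. Let $h\geq1$ be a height attached to $H$.

For an effective divisor $F$ on a model $Y$, write $h_{F,v}$ for its local heights, and put $m_S(F,\cdot)=\sum_{v\in S}h_{F,v}$. If $\psi\colon Y\to\PP^1$ is a morphism and $F\leq\psi^*(\infty)$, then
\begin{equation}
\label{eq:local}
h_{F,v}(Q)\leq\log^+\|\psi(Q)\|_v+O_v(1),
\end{equation}
where the error term is zero for all but finitely many $v$. When we enlarge $K$ in order to define a model or a divisor, we replace $S$ by the set of places above it. This does not change $N_S$.

For a point $P$ with a dense orbit, write $h_n:=h(P_n)$.

\begin{lemma}
\label{lem:orbit}
Suppose that $P\in X(K)$ has a dense orbit.
\begin{enumerate}[(a)]
\item We have $h_n\to\infty$, and $h_{n+1}\leq C_0h_n$ for some constant $C_0$.
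\item If $W\subset X$ is open and dense, then $P_n\in W$ for almost all $n$.
\item For each $m\geq1$, we have $h_{n+m}\leq2c\,e_1(m)\,h_n$ for almost all $n$.
\item If $m\geq1$, $B>0$ and $h_{n+m}\leq Bh_n$ for almost all $n$, then $\alpha_f(P)^m\leq B$. In particular, $\alpha_f(P)\leq\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $P_n$ are distinct, so $h_n\to\infty$ by Northcott's theorem. The rest of (a) is the usual height bound for a rational map on its domain of definition.

By \cite[Corollary 1.5]{BGT}, the times at which a well-defined orbit of a rational map lies in a closed subset form the union of a set of density zero and finitely many arithmetic progressions. If $P_n\in X\setminus W$ along an infinite progression, then the whole orbit lies in finitely many subvarieties of dimension less than $d$. This proves (b).

Part (c) follows from \eqref{eq:c2}, (a) and (b). For (d), the inequality $h_{(j+1)m}\leq Bh_{jm}$ holds for almost all $j$, and $h_{(j+1)m}\leq C_0^mh_{jm}$ holds for the others. Hence $\log h_{jm}\leq j\log B+o(j)$, and (a) gives $\alpha_f(P)^m\leq B$. The last assertion follows from (c) on letting $m\to\infty$.
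\end{proof}

The next lemma is essentially due to Matsuzawa--Wang \cite{MW} and Xie \cite{Xie}. We include its short derivation from Lemma \ref{lem:volume}.

\begin{lemma}
\label{lem:generic}
Suppose that $\lambda_1>\lambda_2$ and that $P$ has a generic orbit. Then $h_n^{1/n}\to\lambda$. Moreover, for each sufficiently large $m$, we have $h_{n+m}\geq h_n$ for all large $n$.
\end{lemma}

\begin{proof}
Fix $\rho$ with $\mu<\rho<1$. Put $t=2e_1(m)/e_1(2m)$, which tends to $0$ because $\lambda>1$. Pulling back \eqref{eq:c2} by $f^m$ gives $tH_{2m}\preceq aH_m$, where $a=c\,t\,e_1(m)$ is subexponential in $m$. Apply Lemma \ref{lem:volume} with $M=tH_{2m}$, $N=H_m$ and $b=1$. Here $\deg M-\deg N=e_1(m)$. It follows that, for large $m$, we have $t\leq1/2$ and the divisor $\frac18H_0+tH_{2m}-H_m$ is big. Fix such an $m$. Since the orbit is generic,
\[
t\,h_{n+2m}\geq h_{n+m}-\tfrac18h_n-O(1).
\]
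If $n$ is large and $h_n\leq2h_{n+m}$, this gives $h_{n+2m}\geq h_{n+m}/(2t)$. So the same condition holds for $n+m$. Since $h\geq1$, each residue class modulo $m$ contains arbitrarily large $n$ with $h_n\leq2h_{n+m}$. Therefore $h_{n+m}\geq h_n/(2t)\geq h_n$ for all large $n$. As $(2t)^{-1/m}\to\lambda$, we get $\liminf_nh_n^{1/n}\geq\lambda$. Lemma \ref{lem:orbit}(d) gives the matching upper bound.
\end{proof}

For birational surface maps, Xie \cite{Xie} proved the Kawaguchi--Silverman conjecture: the limit $h_n^{1/n}\to\lambda$ holds for every dense orbit, generic or not.

\subsection{The height inequality}
\label{sec:inequality}
We need the following special case of the General Theorem of Ru--Vojta. Their theorem allows any divisors that intersect properly, and disjoint divisors do so. Their constant $\beta$ is defined by a sum of dimensions of spaces of sections, whose limit is the integral above.

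\begin{theorem}[{\cite{RV}}]
\label{thm:RV}
Let $Y$ be a smooth projective variety over $K$, let $L$ be a big $\Q$-divisor on $Y$, and let $F_1,\ldots,F_k$ be nonzero effective divisors with pairwise disjoint supports. For every $\varepsilon>0$, the inequality
\[
\sum_{i=1}^k\beta(L,F_i)\,m_S(F_i,Q)\leq(1+\varepsilon)h_L(Q)+O(1)
\]
holds for all $Q\in Y(K)$ outside a proper closed subset.
\end{theorem}

\begin{proposition}
\label{prop:height}
Suppose that $\mu<\lambda$, and let $\rho>\mu$. Let $E_1,E_2,E_3$ be distinct fast prime divisors of $X$, and let $\psi_i\in K(X)$ have a pole along $E_i$. For every sufficiently large $m$, there are a constant $C$ and a dense open set $W\subset X$ such that
\[
h(f^m(Q))\leq\rho^mh(Q)+C\sum_{i=1}^3N_S\big(\psi_i(f^m(Q))\big)+C\qquad\text{for all }Q\in W(K).
\]
\end{proposition}

\begin{proof}
Choose a model $X'$ on which each $\psi_i$ is a morphism to $\PP^1$ and the strict transforms $E_i'$ are pairwise disjoint. For the second condition, blow up the scheme-theoretic intersections $E_i\cap E_j$ and then resolve singularities. We have $E_i'\leq\psi_i^*(\infty)$.

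Choose a rational number $\tau$ with $\mu<\tau<\min(\rho,\lambda)$. Let $m$ be so large that $45\tau^m\leq\rho^m$ and that Lemma \ref{lem:beta} holds, with the parameter $\tau$, for all three divisors. Let $Y$ be a model on which $f^m$ lifts to a morphism to $X'$. Enlarge $K$ so that all these objects are defined over $K$. The divisors $F_i=(f^m)^*E_i'$ on $Y$ are nonzero, effective and pairwise disjoint. Put $T_i=e_1(m)/\deg F_i$, and abbreviate
\[
x=\tau^mh(Q),\qquad y=h(f^m(Q)),\qquad z_i=N_S\big(\psi_i(f^m(Q))\big).
\]
The following inequalities hold for $K$-points $Q$ of a dense open set.

By \eqref{eq:local} and Lemma \ref{lem:beta}(a),
\[
T_i\,m_S(F_i,Q)\geq T_i\,h_{F_i}(Q)-T_iz_i-O(1)\geq\tfrac9{10}y-x-T_iz_i-O(1).
\]
The functions $m_S(F_i,\cdot)$ are bounded below. So Lemma \ref{lem:beta}(b) and Theorem \ref{thm:RV}, with $L=\tau^mH_0+H_m$ and $\varepsilon=0.03$, give
\[
\tfrac25\sum_{i=1}^3T_i\,m_S(F_i,Q)\leq1.03\,(x+y)+O(1).
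\]
Combining the two, we find
\[
1.08\,y-1.2\,x\leq1.03\,(x+y)+\tfrac25\sum_iT_iz_i+O(1).
\]
Thus $y\leq45x+8\sum_iT_iz_i+O(1)$, as required.
\end{proof}

\subsection{The Laurent property}
\label{sec:proofB}

\begin{proof}[Proof of Theorem \ref{thm:laurent}]
We first prove (2). By hypothesis and Lemma \ref{lem:orbit}(d), we have $\mu<\alpha_f(P)\leq\lambda$. Suppose that $\limsup_n(\deg\Pi_n)^{1/n}>\mu$. By Lemma \ref{lem:newpoles}, there is a $k$ such that $\Pi_{k+i}$ has a fast component $E_i$ for $i=1,2,3$. These three divisors are distinct, and $\psi_i=\varphi\circ f^{k+i}$ has a pole along $E_i$.

Choose $\rho$ with $\mu<\rho<\alpha_f(P)$. Take $m$ so large that Proposition \ref{prop:height} applies and $2\rho^m<\alpha_f(P)^m$. For almost all $n$, the point $P_n$ lies in $W$ and
\[
\psi_i(f^m(P_n))=\varphi(P_{n+m+k+i})\in\calo_S\qquad(i=1,2,3).
\]
Hence $h_{n+m}\leq\rho^mh_n+C\leq2\rho^mh_n$ for almost all $n$. Lemma \ref{lem:orbit}(d) now gives $\alpha_f(P)^m\leq2\rho^m$, a contradiction.

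In case (1) we have $\mu<1\leq\alpha_f(P)$, so (2) applies. It shows that $\deg\Pi_n<1$ for all large $n$, which means that $\Pi_n=0$.
\end{proof}

\subsection{Density zero and finiteness}
\label{sec:proofC}

\begin{proof}[Proof of Theorem \ref{thm:siegel}(1)]
We have $h_n^{1/n}\to\lambda>1$, by Lemma \ref{lem:generic} or by Xie's theorem. Since the Laurent property fails, $\limsup_n(\deg\Pi_n)^{1/n}\geq1>\mu$. By Lemma \ref{lem:newpoles}, there is a $k$ such that every $\Pi_n$ with $n\geq k$ has a fast component.

Suppose that the set $\caln$ of those $n$ for which $\varphi(P_n)$ is defined and $N_S(\varphi(P_n))\leq\theta^n$ has positive upper density. Cut the nonnegative integers into blocks of a fixed large length. The blocks that contain three elements of $\caln$ have positive upper density, and there are only finitely many possible patterns in a block. So there are integers $0\leq j_1<j_2<j_3$ such that
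\[
\caln':=\{n: n+j_1,\ n+j_2,\ n+j_3\in\caln\}
\]
has upper density $\eta>0$.

Apply Proposition \ref{prop:height} to $\psi_i=\varphi\circ f^{k+j_i}$ and to fast components of $\Pi_{k+j_i}$, with $\mu<\rho<1$ and $m$ large. Outside a set of density zero, every $n$ with $n+m+k\in\caln'$ satisfies
\[
h_{n+m}\leq\rho^mh_n+O(\theta^n)\leq h_n ,
\]
because $\theta^n=o(h_n)$. Thus $\log(h_{n+m}/h_n)\leq0$ on a set of upper density $\eta$. By Lemma \ref{lem:orbit}, the same quantity is at most $\log(2c\,e_1(m))$ for almost all $n$, and it is bounded above for all $n$. Its averages telescope:
\[
\frac1J\sum_{n=0}^{J-1}\log\frac{h_{n+m}}{h_n}=\frac1J\sum_{i=0}^{m-1}\log\frac{h_{J+i}}{h_i}\longrightarrow m\log\lambda .
\]
Therefore $m\log\lambda\leq(1-\eta)\log(2c\,e_1(m))$. The number $\eta$ does not depend on $m$. Dividing by $m$ and letting $m\to\infty$ gives $\log\lambda\leq(1-\eta)\log\lambda$, which is false.
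\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siegel}(2)]
The three wandering poles are fast by Proposition \ref{prop:gap}. Apply Proposition \ref{prop:height} with $\psi_1=\psi_2=\psi_3=\varphi$ and $\mu<\rho<1$. Take $m$ so large that $\rho^m\leq1/2$ and Lemma \ref{lem:generic} applies. For all large $n$,
\[
h_{n+m}\leq\tfrac12h_{n+m}+3C\,N_S(\varphi(P_{n+m}))+C.
\]
Since $h_n\to\infty$, this proves the assertion.
\end{proof}

\section{Surface maps and recurrences of order two}
\label{sec:surfaces}

\subsection{Birational maps of surfaces}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
By Theorem \ref{thm:siegel}(1), the pair $(f,\varphi)$ has the Laurent property. We now work over $\Qbar$. After blowing up $X$, we may assume that $\varphi$ is a morphism to $\PP^1$. By Diller--Favre \cite[Theorem 0.1]{DillerFavre}, further blow-ups make $f$ algebraically stable: if $f$ contracts a curve to a point $Q$, then the forward orbit of $Q$ never meets a point of indeterminacy.

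Let $B$ be the union of the polar curves of all the functions $\varphi\circ f^n$ with $n\geq0$. It is a finite union, so $U=X\setminus B$ is open. We claim that $f$ sends the generic point of every irreducible curve $E\not\subset B$ into $U$. If $f$ maps $E$ dominantly to a polar curve of $\varphi\circ f^n$, then $E$ is a pole of $\varphi\circ f^{n+1}$, which is impossible. Suppose instead that $f$ contracts $E$ to a point $Q$ on a polar curve of $\varphi\circ f^n$. By algebraic stability, $\varphi\circ f^n$ is a morphism to $\PP^1$ near $Q$, so its value at $Q$ is $\infty$. Again $E$ is a pole of $\varphi\circ f^{n+1}$. This proves the claim.

It follows that, for $\psi\in\calo(U)$, the function $\psi\circ f$ has no polar curve in $U$. So $f^*\calo(U)\subset\calo(U)$. The ring of regular functions on a normal algebraic surface is finitely generated (Zariski \cite{Zariski}; see \cite[Corollary 6.3]{Schroer}). Hence $V=\operatorname{Spec}\calo(U)$ is a normal affine variety, $f$ induces an endomorphism of $V$, and $\varphi\in\calo(V)$.

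If $V$ were a curve, then $f$ would preserve a fibration. A birational surface map that preserves a fibration has $\lambda_1=1$ \cite[Section 4]{DillerFavre}. So $V$ is a surface, and $\Qbar(X)$ is algebraic over the fraction field of $\calo(U)$. Since $\calo(U)$ is integrally closed in $\Qbar(X)$, the two fields are equal. Thus $V$ is birational to $X$.

Finally, Abboud \cite{Abboud} proved that the first dynamical degree of a dominant endomorphism of a normal affine surface in characteristic zero is an algebraic integer of degree at most $2$.
\end{proof}

\begin{remark}
When the endomorphism is an automorphism, a theorem of Gizatullin shows that $V$ can be completed by either a chain or a cycle of rational curves (see \cite{Abboud}). H\'enon maps belong to the first class. The Markov surfaces and the surfaces $Y_1(C)$ belong to the second.
\end{remark}

\subsection{Recurrences}

\begin{proof}[Proof of Corollary \ref{cor:recurrence}]
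Let $f(x,y)=(y,R(x,y))$ on $X=\PP^2$, and let $P=(a_0,a_1)$. The map $f$ is dominant, of topological degree $\lambda_2=q$. We have $P_n=(a_n,a_{n+1})$ and $\limsup_nh(P_n)^{1/n}=\alpha>1$, so the points $P_n$ are distinct.

We first show that the orbit is dense. If it is not, then the closure of a sufficiently late tail of the orbit is a finite union of curves, each of which $f$ maps dominantly to one of them. So there is an irreducible curve $\Gamma$, mapped dominantly to itself by some $f^k$, which contains $P_{n_0+jk}$ for some $n_0$ and all $j\geq0$. The degree of $f^k|_\Gamma$ is a residue degree in a field extension of degree $q^k$, so it is at most $q^k$. Comparing heights on the normalization of $\Gamma$ gives
\[
h(P_{n_0+(j+1)k})\leq(q^k+\varepsilon)\,h(P_{n_0+jk})+O_\varepsilon(1)
\]
for every $\varepsilon>0$. Together with $h(P_{n+1})=O(h(P_n))$, this gives $\alpha\leq q$, contrary to the hypothesis.

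By Lemma \ref{lem:orbit}(d), we now have $\lambda_1\geq\alpha>\lambda_2$. Theorem \ref{thm:laurent}(1) with $\varphi=x$ gives a nonzero $\Delta_0\in\Z[x_0,x_1]$ such that every $x_n$ lies in $\Q[x_0,x_1,\Delta_0^{-1}]$.

It remains to control the rational primes in the denominators. Choose an integer $N\geq1$ such that, for every prime $p\nmid N$, the reduction of $R$ modulo $p$ is defined and depends on $x$. The reductions of $y$ and $R$ are then algebraically independent, so the $p$-adic Gauss valuation $v_p$ satisfies $f_*v_p=v_p$. Hence $v_p(x_n)=v_p(x_0)=0$ for all $n$. Unique factorization in $\Z[x_0,x_1]$ gives (1) with $\Delta=N\Delta_0$.

If $q=1$, then $f$ is birational, and $\alpha=\lambda_1$ by Xie's theorem. So (2) follows from Corollary \ref{cor:surface}.
\end{proof}

\section{Friezes of indefinite type in rank two}
\label{sec:friezes}

Let $C$ be as in Corollary \ref{cor:frieze}. Put $c_j=b$ for odd $j$ and $c_j=a$ for even $j$. The cluster variables $u_j$, for $j\in\Z$, are defined by $u_1=x_1$, $u_2=x_2$ and
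\begin{equation}
\label{eq:exchange}
u_{j-1}u_{j+1}=u_j^{c_j}+1 .
\end{equation}
By \cite{BFZ}, the cluster algebra is $\cala_C=\Z[u_0,u_1,u_2,u_3]$, and its spectrum is
\[
Y_1(C):\quad u_0u_2=u_1^b+1,\qquad u_1u_3=u_2^a+1 .
\]
Let $Y$ be its fiber over $\Q$, a smooth affine surface. The shift $u_j\mapsto u_{j+2}$ defines an automorphism $f$ of $Y$. A positive integral frieze is a point $P\in Y(\Q)$ at which every $u_j$ is a positive integer, and its columns are the values of $(u_1,u_2)$ at the points $P_n$ (see \cite[Section 2]{Zhang}).

The density in the next lemma is also obtained, by another argument, for the orbits considered in \cite{dSGZ}.

\begin{lemma}
\label{lem:frieze}
The automorphism $f$ has no periodic curve in $Y_{\Qbar}$. The orbit of a positive integral frieze is generic, and $\log u_j(P)$ grows at least exponentially as $j\to+\infty$.
\end{lemma}

\begin{proof}
If a sequence $t_j\geq0$ satisfies $t_{j-1}+t_{j+1}\geq c_jt_j$, then $s_j=\sqrt{c_j}\,t_j$ satisfies
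\begin{equation}
\label{eq:convex}
s_{j-1}+s_{j+1}\geq\sqrt{ab}\,s_j\geq\sqrt5\,s_j .
\end{equation}

Suppose that $\Gamma$ is a periodic irreducible curve, and let $w$ be a point at infinity of its normalization. Let $t_j\geq0$ be the order of the pole of $u_j|_\Gamma$ at $w$, taken to be $0$ if there is no pole. These numbers are not all zero. They are periodic in $j$, because some power of $f$ fixes $w$. By \eqref{eq:exchange} they satisfy \eqref{eq:convex}, which is impossible at an index where $s_j$ is maximal.

Now take $t_j=\log u_j(P)$. The first inequality in \eqref{eq:convex} is then strict. The $s_j$ lie in a closed discrete subset of $[0,\infty)$, so they cannot decrease strictly forever. Once $s_j\geq s_{j-1}$, we have $s_{i+1}>(\sqrt5-1)s_i$ for all $i\geq j$. This proves exponential growth.

In particular, the orbit is infinite. By Bell's theorem \cite{Bell} for automorphisms of affine varieties, a curve that contains infinitely many $P_n$ contains those indexed by an infinite arithmetic progression. The closure of these points would contain a periodic curve. So the orbit is generic.
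\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frieze}]
Let $X$ be a smooth projective compactification of $Y$ over $\Q$, and let $S=\{\infty\}$. Since the orbit is generic,
\begin{equation}
\label{eq:columns}
\log\max(F_{1,n},F_{2,n})=O(h_n).
\end{equation}
By Lemmas \ref{lem:frieze} and \ref{lem:orbit}(d), we have $\lambda_1\geq\alpha_f(P)>1=\lambda_2$.

Since $Y$ is smooth and $\varphi\notin\calo(Y)$, the function $\varphi$ has a pole along a prime divisor $E\subset X_{\Qbar}$ that meets $Y$. The curves $f^{-n}(E\cap Y)$ are distinct by Lemma \ref{lem:frieze}. So $E$ is wandering, and it is fast by Proposition \ref{prop:gap}.

Choose a nonzero $\psi\in\cala_C$ that vanishes on $E\cap Y$. Let $E'$ be the strict transform of $E$ on a model on which $\varphi$ and $\psi$ are morphisms to $\PP^1$. Then $E'$ is a pole of both $\varphi$ and $1/\psi$. For large $n$, the value $\psi(P_n)$ is a nonzero integer, so $|1/\psi(P_n)|\leq1$. We apply \eqref{eq:local} to $1/\psi$ at the archimedean places and to $\varphi$ at the finite places. This gives
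\[
h_{E'}(P_n)\leq N_S(\varphi(P_n))+O(1).
\]

Choose a rational $\rho$ with $\mu<\rho<1$, and a large $m$ with $\rho^m\leq2/5$. By Lemmas \ref{lem:beta}(a) and \ref{lem:generic}, for all large $n$,
\[
T_m\,h_{E'}(P_{n+m})\geq\tfrac9{10}h_{n+m}-\rho^mh_n-O(1)\geq\tfrac12h_{n+m}-O(1).
\]
Hence the logarithm of the denominator of $\varphi(P_n)$ is at least $h_n/(3T_m)$ for all large $n$. The corollary follows from \eqref{eq:columns}.
\end{proof}

\end{document}
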